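\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Complete families of supersingular curves]
{Twists of van der Geer--van der Vlugt curves and complete families of
smooth supersingular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every positive characteristic and for arbitrarily large $g$,
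the moduli space of smooth curves of genus $g$ contains complete rational curves
all of whose points are supersingular. They sweep out subvarieties of unbounded
dimension. The families are quotients of pencils of twists of
van der Geer--van der Vlugt curves and of their fibre products, and we determine
exactly when such a quotient stays smooth at infinity. As applications, we obtain
non-isotrivial smooth fibrations with trivial monodromy over complete curves,
and complete families of curves attaining the Hasse--Weil bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number, $\F$ an algebraic closure of $\F_p$, and $q$ a power
of $p$. For an $\F_q$-linearized polynomial $R(z)=\sum_i a_iz^{q^i}$, the equation
$y^q-y=zR(z)$ defines a \emph{van der Geer--van der Vlugt curve} \cite{GV92}.
These curves are \emph{supersingular}: their Jacobians are isogenous to powers of
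a supersingular elliptic curve. Following Ito, Takeuchi and Tsushima \cite{ITT},
we call the curves attached to $R(z)+cz$ the \emph{twists} of the given curve.
In characteristic $2$, they compute Frobenius eigenvalues of twists and use them
to construct maximal curves. Here we regard $c$ as a geometric parameter and let
it tend to infinity.

Let $M_g$ be the coarse moduli space of smooth curves of genus $g$ over $\F$, and
let $M_g^{\mathrm{ss}}$ be the closed subset of supersingular curves. In the
moduli space of principally polarized abelian varieties, which has dimension
$g(g+1)/2$, the supersingular locus has dimension $\lfloor g^2/4\rfloor$
\cite{LO}. The expected dimension of $M_g^{\mathrm{ss}}$ is therefore negative for
$g\ge9$. Van der Geer and van der Vlugt \cite{GV95} showed that for $p=2$ it is
nevertheless nonempty for all $g$, and that its dimension is unbounded. Urbanik
and Yang \cite{UY} have recently obtained restrictions on where its
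positive-dimensional components can lie as $p$ varies.

We ask whether a moving family of supersingular curves must acquire a singular
member; that is, whether $M_g^{\mathrm{ss}}$ can contain a complete curve. Such a
family has finite monodromy on $H^1$. Over the complex numbers, finite monodromy
forces a family of smooth curves to be isotrivial. Moret-Bailly's supersingular
pencils of genus $2$ \cite{MB} show that this fails in characteristic $p$, but
they have reducible fibres. In genus $3$ and odd characteristic, complete
examples can be obtained from the description of supersingular abelian threefolds
by flags of isogenies; see Oort \cite{O95} and \cite{LO}. That method depends on
the density of Jacobians among abelian threefolds. We know of no earlier examples
of unbounded genus, in any characteristic.

We now state our results. Let $q\ge4$ and $n\ge2$, and write
$[i]\coloneqq(q^i-1)/(q-1)$. For $b=(b_1,\dots,b_{n-1})\in\F^{n-1}$ and $c\in\F$,
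put $b_n\coloneqq1$ and let $Y_{b,c}$ be the smooth projective model of
\begin{equation}\label{eq:intro}
\begin{aligned}
w+x^2w^q&=c+\sum_{i=1}^n b_ix^{[i]} &&\text{if $q$ is even},\\
w+\sum_{i=1}^n b_ix^{2[i]}w^{q^i}&=c+x &&\text{if $q$ is odd}.
\end{aligned}
\end{equation}

\begin{theorem}[see Theorem~\ref{main}]\label{MT1}
Put $g\coloneqq\lfloor q^n/2\rfloor$.
\begin{enumerate}
\item[{\rm (1)}] Every $Y_{b,c}$ is a non-hyperelliptic supersingular curve of
genus $g$.
\item[{\rm (2)}] For each $b$, the map $c\mapsto Y_{b,c}$ extends to a nonconstant
morphism $\PP^1\to M_g^{\mathrm{ss}}$. Its value at $\infty$ is a smooth
hyperelliptic curve.
\item[{\rm (3)}] The closure of the union of these complete curves has dimension
at least $n$.
\end{enumerate}
\end{theorem}

The smallest example is the pencil $w+x^2w^4=c+x^5$ of genus $8$ in
characteristic $2$.

By a \emph{Kodaira fibration} we mean a non-isotrivial smooth proper family of
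curves of genus at least $2$ over a smooth projective geometrically connected
curve.

\begin{theorem}[see Theorem~\ref{kodaira}]\label{MT2}
For $g=\lfloor q^n/2\rfloor$, there is a Kodaira fibration $\pi\colon S\to B$ of
genus $g$ over $\F$ whose relative Jacobian is isogenous to $E^g\times B$, with $E$
a supersingular elliptic curve. In particular, $R^1\pi_*\Z_\ell$ is constant for
every prime $\ell\ne p$.
\end{theorem}

A curve of genus $g$ over $\F_{Q^2}$ is \emph{maximal} if it has $Q^2+1+2gQ$
rational points. The pencils with $b=0$ give complete families of such curves.

\begin{theorem}[see Theorems~\ref{maximal} and~\ref{explicit}]\label{MT3}
Put $Q\coloneqq q^n$, and assume that $n$ is odd if $q$ is odd. There is a Kodaira
fibration $S\to B$ of genus $\lfloor Q/2\rfloor$ over $\F_{Q^2}$ whose fibre at each
closed point of odd degree is maximal over the residue field. If $q$ is even, we
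can take for $B$ the curve $s^2+s=\tau^{Q+1}$, and then $S$ has the same zeta
function as $B\times B$.
\end{theorem}

The curves \eqref{eq:intro} are quotients of curves $A(y)=zR(z)+cz^2$ by the
scalar action of $\F_q^\times$. As $c\to\infty$, the latter curves break up, and
components of positive genus appear above several discs in the $z$-line. We find
one such disc with trivial stabilizer in $\F_q^\times$, so that the component above
it survives in the quotient. In the cases \eqref{eq:intro}, the genus of this
component is already the whole genus of the quotient. Hence there is no room for
any other component. Theorem~\ref{iff} shows that the other pencils of this shape,
apart from those with $\deg A=\deg R=q$, do degenerate.

Scalar quotients of van der Geer--van der Vlugt curves were used by Bartoli,
Borges, Timpanella and Zini \cite{BBTZ} to obtain maximal curves without
automorphisms. For even $q$, the curves $Y_{b,c}$ are of the kind they consider.
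Our contribution concerns the fibre at infinity. Locating components of a wild
cover by expansion about suitable centres is a known technique; see Lehr and
Matignon \cite{LM}. The translation identity in Lemma~\ref{translate} is a form
of the calculation behind the Heisenberg groups of \cite{GV92}, written with the
adjoint polynomials used in \cite[Section~7]{ITT}.

\begin{remark}
The genera in Theorem~\ref{MT1} form a thin set. Our results do not decide whether
supersingular curves of every genus exist in odd characteristic. We also do not
know whether $M_g^{\mathrm{ss}}$ contains complete surfaces for arbitrarily large $g$.
\end{remark}

\subsubsection*{The organization of this paper}
Section~\ref{S:review} recalls what we need about van der Geer--van der Vlugt
curves and their fibre products. In Section~\ref{S:quotients}, we form the scalar
quotients and compute their genera. Section~\ref{S:reduction} treats their stable
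reduction at $c=\infty$. Theorems~\ref{MT1} and~\ref{MT2} are proved in
Section~\ref{S:main}, and Theorem~\ref{MT3} in Section~\ref{S:maximal}.

\subsubsection*{Notation}
Throughout, $q\ge4$ is a power of $p$, and $\ell\neq p$ is a prime. An affine
equation stands for its smooth projective model. For a curve $C$ over a field,
$H^1(C)$ is its geometric \'etale cohomology with coefficients in $\Q_\ell$. For an
additive polynomial $A$ over $\F$, we write $\Ker A$ for its group of roots.

\section{Review of van der Geer--van der Vlugt curves}\label{S:review}

\subsection{Fibre products and supersingularity}

Until the end of Section~\ref{S:reduction}, we fix integers $m,e\ge1$ and
polynomials over $\F$
\[
A(y)=\sum_{i=0}^m\alpha_iy^{q^i},\qquad R(z)=\sum_{i=1}^ea_iz^{q^i}
\qquad(\alpha_0\alpha_ma_e\ne0).
\]
Put $f_c(z)\coloneqq zR(z)+cz^2$, and let $X_c$ be the curve
\begin{equation}\label{eq:X}
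A(y)=f_c(z).
\end{equation}
The degree $q^e+1$ of $f_c$ is prime to $p$. Thus $X_c$ is a connected Galois cover
of the $z$-line with group $\Ker A$. It is \'etale over $\A^1$ and totally ramified
over $\infty$, and
\begin{equation}\label{eq:gX}
2g(X_c)=(q^m-1)q^e;
\end{equation}
see \cite[Proposition~3.7.10]{St}.

Let $\Lambda$ be the set of $\lambda\in\F$ such that
\[
\lambda A(y)=L_\lambda(y)^q-L_\lambda(y)
\]
for some $\F_q$-linearized polynomial $L_\lambda$. This polynomial is unique and has
degree less than $q^m$.

\begin{lemma}\label{Lambda}
The map $\lambda\mapsto L_\lambda|_{\Ker A}$ is an isomorphism of $\F_q$-vector spaces
$\Lambda\to\Hom_{\F_q}(\Ker A,\F_q)$. The polynomial $y$ is an $\F$-linear combination
of the $L_\lambda(y)$.
\end{lemma}

\begin{proof}
The $\F_q$-linearized polynomials $L$ of degree less than $q^m$ form an $\F$-vector
space of dimension $m$. Restriction maps this space injectively, hence bijectively,
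to $\Hom_{\F_q}(\Ker A,\F)$. We have $L(\Ker A)\subset\F_q$ if and only if $L^q-L$
vanishes on $\Ker A$, that is, if and only if $L^q-L$ is a scalar multiple of $A$.
This gives the first assertion. The second holds because
$\Hom_{\F_q}(\Ker A,\F_q)$ spans $\Hom_{\F_q}(\Ker A,\F)$.
\end{proof}

For $\lambda\in\Lambda\setminus\{0\}$, put
$\eta_\lambda\coloneqq L_\lambda(y)+L_\lambda(y)^p+\dots+L_\lambda(y)^{q/p}$. On $X_c$ we have
\begin{equation}\label{eq:eta}
\eta_\lambda^p-\eta_\lambda=\lambda f_c(z).
\end{equation}

\begin{proposition}\label{ss}
For every $c\in\F$, the curve $X_c$ is supersingular.
\end{proposition}

\begin{proof}
If $P\in\F[z]$ is additive of degree at least $p$, then $\eta^p-\eta=zP(z)$ is
supersingular. See \cite[Proposition~1.3]{GV95} for $p=2$, and
\cite[Theorem~13.7]{GV92} and \cite{BHMSSV} for odd $p$. By Lemma~\ref{Lambda},
every nonzero homomorphism $\Ker A\to\F_p$ is the restriction of some $\eta_\lambda$.
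So the quotients of $X_c$ by the subgroups of index $p$ in $\Ker A$ are the curves
\eqref{eq:eta}, and they are supersingular. Decompose
$H^1(X_c)\otimes\overline\Q_\ell$ into characters of $\Ker A$. The trivial character
does not occur, and every other one has a kernel of index $p$. Hence the Jacobians
of these quotients generate $\Jac(X_c)$.
\end{proof}

\subsection{The pencil of twists}

Let $k\subset\F$ be a field containing $\F_q$ and the coefficients of $A$ and $R$.

\begin{lemma}\label{smooth}
The curves $X_c$ are the fibres of a smooth proper family $\mathcal X\to\A^1_k$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the normalization of $\PP^1_z\times\A^1_c$ in the function field
of the surface \eqref{eq:X}. It is finite and flat of degree $M\coloneqq q^m$, and
it is \'etale where $z\ne\infty$. Put $N\coloneqq q^e+1$, choose integers $i,j$ with
$iM+jN=1$, and set $v\coloneqq z^{-i}y^{-j}$ and $u\coloneqq y^Mz^{-N}$. Then
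$z=v^{-M}u^{-j}$ and $y=v^{-N}u^i$. After division by $z^N$, the equation
\eqref{eq:X} takes the form
\[
\alpha_mu-a_e+vG=0,\qquad G\in k[c,v,u^{\pm1}].
\]
This surface is smooth over $\A^1_c$ near the section $v=0$, $u=a_e/\alpha_m$. By
Zariski's main theorem, a neighbourhood of that section is open in $\mathcal X$.
Since $1/z=v^Mu^j$, the section accounts for the full degree $M$ above every point
with $z=\infty$. Hence $\mathcal X$ has no other points there.
\end{proof}

\section{Geometry of the scalar quotients}\label{S:quotients}

\subsection{The curves $Y_c$}

An element $\zeta\in\F_q^\times$ acts on $\mathcal X$ by
\[
(z,y)\mapsto(\zeta z,\zeta^2y).
\]
Put $\mathcal Y\coloneqq\mathcal X/\F_q^\times$. The group has order prime to $p$, so
$\mathcal Y\to\A^1_k$ is smooth and proper with fibres $Y_c\coloneqq X_c/\F_q^\times$.
The functions $x\coloneqq z^{q-1}$ and $w\coloneqq y/z^2$ are invariant, and
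$\F(z,y)=\F(z,w)$ has degree at most $q-1$ over $\F(x,w)$. Hence $\F(Y_c)=\F(x,w)$.
Dividing \eqref{eq:X} by $z^2$, we find that $Y_c$ is the curve
\begin{equation}\label{eq:Y}
\sum_{i=0}^m\alpha_ix^{2[i]}w^{q^i}=c+\sum_{i=1}^ea_ix^{[i]}.
\end{equation}

\begin{proposition}\label{genus}
For every $c\in\F$, the curve $Y_c$ is supersingular, and its genus $g$ is given by
\[
2g=\begin{cases}[m]\,q^e&\text{if $q$ is even},\\
[m]\,(q^e-1)&\text{if $q$ is odd}.\end{cases}
\]
In particular, $g\ge2$.
\end{proposition}

\begin{proof}
Supersingularity follows from Proposition~\ref{ss}. The tame cover $X_c\to Y_c$ can
ramify only where $z=0$ or $z=\infty$. It is totally ramified at the point at
infinity and at $(z,y)=(0,0)$. The other $q^m-1$ points with $z=0$ have stabilizer
$\{\zeta\mid\zeta^2=1\}$. Put $\epsilon\coloneqq0$ for even $q$ and $\epsilon\coloneqq1$ for odd
$q$. The Hurwitz formula reads
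\[
2g(X_c)-2=(q-1)(2g-2)+2(q-2)+\epsilon(q^m-1).
\]
By \eqref{eq:gX}, this gives $(q-1)\,2g=(q^m-1)(q^e-\epsilon)$.
\end{proof}

\subsection{The curves $Y_c$ are not hyperelliptic}

\begin{proposition}\label{nonhyp}
Assume that $q$ is even, $m=1$ and $e\ge2$, or that $q$ is odd, $m\ge2$ and $e=1$.
Then $Y_c$ is not hyperelliptic for any $c\in\F$.
\end{proposition}

\begin{proof}
Suppose that $\F(Y_c)$ has a rational subfield $F_0$ of index $2$.

Let $q$ be even. The cover $X_c\to\PP^1_x$ is Galois with group
$\Ker A\rtimes\F_q^\times$, and $\F_q^\times$ is transitive on $\Ker A\setminus\{0\}$.
Thus $\F_q^\times$ is a maximal subgroup, and the extension $\F(Y_c)/\F(x)$, of degree
$q>2$, has no proper intermediate field. It follows that $F_0(x)=\F(Y_c)$.
Riemann's inequality \cite[Corollary~3.11.4]{St} now gives $g\le(q-1)(2-1)$. This
contradicts $g\ge q^2/2$.

Let $q$ be odd. Dividing \eqref{eq:X} by $a_1$, we may assume $R(z)=z^q$. For
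$\lambda\in\Lambda\setminus\{0\}$, the function $w_\lambda\coloneqq L_\lambda(y)/z^2$ lies in
$\F(Y_c)$ and satisfies
\begin{equation}\label{eq:quad}
\frac{w_\lambda^q}{\lambda}\,x^2-x-\Bigl(\frac{w_\lambda}{\lambda}+c\Bigr)=0.
\end{equation}
By Proposition~\ref{genus}, applied with $(y^q-y)/\lambda$ in place of $A$, the field
$\F(x,w_\lambda)$ has genus $(q-1)/2\ge2$. By \eqref{eq:quad}, it is quadratic over
$\F(w_\lambda)$. In a hyperelliptic function field, the rational subfield of index $2$
is generated by the ratios of regular differentials. Since $\F(Y_c)$ is separable
over $\F(x,w_\lambda)$, pulling back differentials shows that $w_\lambda\in F_0$.

Lemma~\ref{Lambda} then gives $w\in F_0$, so $x\notin F_0$. Hence each of the
quadratic equations \eqref{eq:quad} is a scalar multiple of the minimal equation of
$x$ over $F_0$. They have the same linear coefficient, so they coincide. For nonzero
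$\lambda,\mu\in\Lambda$, we get
\[
w_\lambda/w_\mu=\lambda/\mu=(w_\lambda/w_\mu)^q,
\]
and so $\lambda/\mu\in\F_q$. This contradicts $\dim_{\F_q}\Lambda=m\ge2$.
\end{proof}

\section{The stable reduction at infinity}\label{S:reduction}

In this section, $c$ is transcendental over $\F$, and $K$ is the completion of an
algebraic closure of $\F((1/c))$. Thus $|c|>1$, and the residue field of $K$ is $\F$.
Let $X$ and $Y$ be the curves over $K$ obtained from the generic fibres of
$\mathcal X$ and $\mathcal Y$. Let $Y_\infty$ be the stable reduction of $Y$. It is a
stable curve of arithmetic genus $g$ over $\F$.

\subsection{Components and absolute values}

All absolute values below extend that of $K$. We use the following standard form
of the semistable reduction theorem.

\begin{theorem}[{\cite[Section~7]{BL}, \cite[Sections~3 and~4]{BPR}}]\label{semistable}
The absolute values on $K(Y)$ whose residue field is the function field of a curve
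of positive genus over $\F$ are in bijection with the irreducible components of
$Y_\infty$ of positive geometric genus. The residue field is the function field of
the corresponding component.
\end{theorem}

For $t,\rho\in K^\times$, put $\xi\coloneqq(z-t)/\rho$. The Gauss absolute value on
$K(z)=K(\xi)$ has residue field $\F(\xi)$. We call any extension of it to $K(X)$ an
absolute value \emph{above the disc $(t,\rho)$}. Its residue field has degree at most
$q^m$ over $\F(\xi)$.

\begin{lemma}\label{descend}
Assume $|\rho|<|t|$. An absolute value on $K(X)$ above the disc $(t,\rho)$ has the
same residue field as its restriction to $K(Y)$.
\end{lemma}

\begin{proof}
We have $|z-t|=|\rho|$, whereas $|\zeta z-t|=|(\zeta-1)t+\zeta\rho\xi|=|t|$ for
$\zeta\in\F_q^\times\setminus\{1\}$. So the decomposition group of the absolute value in
$\Gal(K(X)/K(Y))=\F_q^\times$ is trivial. The two fields therefore have the same
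completion.
\end{proof}

\subsection{The case of odd characteristic}

\begin{proposition}\label{odd}
Let $q$ be odd. Then $Y_\infty$ has a component birational to the hyperelliptic curve
$A(y)=\xi^2$, of genus $(q^m-1)/2$.
\end{proposition}

\begin{proof}
Choose $t,\rho\in K^\times$ with $R(t)/t=-2c$ and $\rho^2c=1$. Then
\[
|t|=|c|^{1/(q^e-1)}>1>|\rho|.
\]
Take an absolute value above the disc $(t,\rho)$. Since $R(t)+2ct=0$, we have
\[
f_c(t+\rho\xi)=f_c(t)+\xi^2+(t+\rho\xi)R(\rho\xi).
\]
The last term has absolute value at most $|t||\rho|^q=|c|^{1/(q^e-1)-q/2}<1$. Choose
$y_0\in K$ with $A(y_0)=f_c(t)$. Then $|A(y-y_0)-\xi^2|<1$. As $A$ has coefficients in
$\F$, it follows that $|y-y_0|\le1$, and the residue class $\bar y$ of $y-y_0$
satisfies $A(\bar y)=\xi^2$. The field $\F(\xi,\bar y)$ has degree $q^m$ over $\F(\xi)$,
so it is the whole residue field. We conclude by Lemma~\ref{descend} and
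Theorem~\ref{semistable}.
\end{proof}

\subsection{The case of characteristic $2$}

Let $q$ be even. For $t$ in a perfect field containing $\F$, put
\[
R^*(t)\coloneqq\sum_{i=1}^e(a_it)^{1/q^i},\qquad \gamma_R(t)\coloneqq R(t)+R^*(t).
\]

\begin{lemma}\label{translate}
Let $\xi$ be a variable and put $z\coloneqq t+\xi$. Then
\[
zR(z)+\gamma_R(t)^2z^2=tR(t)+\xi R(\xi)+h^2+h
\]
for some $h$ in the $\F_2$-algebra generated by $\xi$, $t$, $R(t)$ and the elements
$(a_it)^{1/q^i}$.
\end{lemma}

\begin{proof}
Write $\sim$ for congruence modulo the elements $h^2+h$ with $h$ in this algebra.
Since $u^2\sim u$, we have
\[
tR(z)=\sum_i\bigl((a_it)^{1/q^i}z\bigr)^{q^i}\sim R^*(t)z,
\]
and hence
\[
\gamma_R(t)^2z^2\sim R(t)z+R^*(t)z\sim zR(t)+tR(z)=\xi R(t)+tR(\xi).
\]
The right-hand side equals $zR(z)+tR(t)+\xi R(\xi)$.
\end{proof}

\begin{proposition}\label{even}
For each $\lambda\in\Lambda\setminus\{0\}$, there is a component $\Gamma_\lambda$ of $Y_\infty$
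whose normalization admits a nonconstant morphism of degree at most $q^m$ to the
hyperelliptic curve
\[
\eta^2+\eta=\lambda\xi R(\xi),
\]
of genus $q^e/2$. These components can be chosen so that
$\Gamma_\lambda\ne\Gamma_\mu$ whenever $\lambda/\mu\notin\F_q$.
\end{proposition}

\begin{proof}
Choose $t=t_\lambda\in K$ with $\gamma_{\lambda R}(t)^2=\lambda c$. This is possible because
$\gamma_{\lambda R}(t)^{q^e}$ is a nonconstant polynomial in $t$. From $|c|>1$ we get
$|t|>1$. Take an absolute value above the disc $(t,1)$. By \eqref{eq:eta} and
Lemma~\ref{translate} for $\lambda R$, there is $h\in K[\xi]$ with
\[
\eta_\lambda^2+\eta_\lambda=\lambda tR(t)+\lambda\xi R(\xi)+h^2+h.
\]
Choose $s\in K$ with $s^2+s=\lambda tR(t)$. Then $\eta\coloneqq\eta_\lambda+h+s\in K(X)$
satisfies $\eta^2+\eta=\lambda\xi R(\xi)$. Hence $|\eta|\le1$, and the residue field
contains the function field of the stated curve. Lemma~\ref{descend} and
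Theorem~\ref{semistable} give the component $\Gamma_\lambda$.

The dominant term of $\gamma_{\lambda R}(t)^2$ is $\lambda^2a_e^2t^{2q^e}$. Thus
$|t_\lambda|=|t_\mu|$, and $(t_\lambda/t_\mu)^{2q^e}$ has residue class $\mu/\lambda$. If
$\lambda/\mu\notin\F_q$, it follows that $|t_\lambda^{q-1}-t_\mu^{q-1}|=|t_\lambda|^{q-1}$. The
inequality $|x-t_\lambda^{q-1}|<|t_\lambda|^{q-1}$ then holds above the disc $(t_\lambda,1)$ and
fails above the disc $(t_\mu,1)$. So the two absolute values differ on $K(Y)$.
\end{proof}

\subsection{The criterion for smoothness}

\begin{theorem}\label{iff}
The curve $Y_\infty$ is smooth if and only if either $q$ is even and $m=1$, or $q$ is
odd and $e=1$. In these cases it is hyperelliptic, and it admits a purely
inseparable morphism of degree at most $q^m$ to the curve in Proposition~\ref{even}
or Proposition~\ref{odd}, respectively.
\end{theorem}

\begin{proof}
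In the two stated cases, Proposition~\ref{genus} shows that the hyperelliptic curve
$H$ in question has genus $g$. So $Y_\infty$ has a component $\Gamma$ of geometric genus
at least $g$. The arithmetic genus of $Y_\infty$ is $g$. Hence $\Gamma$ has genus $g$, all
other components are rational, and the dual graph is a tree. A tree with more than
one vertex has at least two leaves, and stability excludes a rational leaf. Thus
$Y_\infty=\Gamma$ is smooth. By the Hurwitz formula, a nonconstant morphism between
curves of the same genus $g\ge2$ is purely inseparable. Therefore $H$ is a
Frobenius twist of $Y_\infty$, and $Y_\infty$ is hyperelliptic.

If $q$ is odd and $e\ge2$, the component in Proposition~\ref{odd} has genus less
than $g$. If $q$ is even and $m\ge2$, Proposition~\ref{even} gives two distinct
components. In both cases $Y_\infty$ is singular.
\end{proof}

\section{Proof of the main theorem}\label{S:main}

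\subsection{Complete rational curves in $M_g^{\mathrm{ss}}$}

Let $n\ge2$, $b\in\F^{n-1}$ and $b_n=1$. Put $P_b(T)\coloneqq\sum_{i=1}^nb_iT^{q^i}$.
From now on we take
\[
(A(y),R(z))=\begin{cases}(y^q+y,\ P_b(z))&\text{if $q$ is even},\\
(P_b(y)+y,\ z^q)&\text{if $q$ is odd}.\end{cases}
\]
Then \eqref{eq:Y} becomes \eqref{eq:intro}, so $Y_c=Y_{b,c}$. Let $H_b$ be the curve
$\eta^2+\eta=\xi P_b(\xi)$ if $q$ is even, and the curve $P_b(y)+y=\xi^2$ if $q$ is odd.
Note that $1\in\Lambda$ in the first case.

\begin{lemma}\label{finite}
Each isomorphism class of curves contains $H_b$ for only finitely many $b$.
\end{lemma}

\begin{proof}
Let $q$ be even. By \cite[Proposition~4.1]{GV95}, if $H_b\simeq H_{b'}$, then there is
$\theta\in\F^\times$ with $b_i'=\theta^{q^i+1}b_i$ for $1\le i\le n$. The case $i=n$ leaves
finitely many $\theta$.

Let $q$ be odd. The curve $H_b$ determines its branch set $\Ker A\cup\{\infty\}$ up to
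an automorphism of $\PP^1$. There are finitely many ways to choose the two branch
points placed at $0$ and $\infty$. Each choice determines $\Ker A$ up to a scalar. As
the first and last coefficients of $A$ are both $1$, only finitely many scalars are
possible.
\end{proof}

\begin{theorem}\label{main}
Put $g\coloneqq\lfloor q^n/2\rfloor$.
\begin{enumerate}
\item[{\rm (1)}] For $c\in\F$, the curve $Y_{b,c}$ is supersingular and
non-hyperelliptic of genus $g$.
\item[{\rm (2)}] The moduli map of $\mathcal Y$ extends to a nonconstant morphism
$\varphi_b\colon\PP^1\to M_g^{\mathrm{ss}}$, and $\varphi_b(\infty)$ is hyperelliptic.
\item[{\rm (3)}] The closure $Z$ of $\bigcup_b\varphi_b(\PP^1)$ in $M_g$ has dimension at
least $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) This follows from Propositions~\ref{genus} and~\ref{nonhyp}.

(2) The moduli map $\A^1\to M_g$ extends to $\PP^1\to\overline M_g$, and the image of
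$\infty$ is the class of $Y_\infty$. By Theorem~\ref{iff}, this curve is smooth and
hyperelliptic. The extension therefore takes values in $M_g$, and hence in the
closed subset $M_g^{\mathrm{ss}}$. It is nonconstant by (1).

(3) Let $W$ be the closure of $\{\varphi_b(\infty)\mid b\in\F^{n-1}\}$. By
Theorem~\ref{iff}, finitely many Frobenius twists of $W$ together contain the classes
of all the $H_b$. Lemma~\ref{finite} then gives $\dim W\ge n-1$. The hyperelliptic
locus is closed and contains $W$. By (1), it contains no irreducible component of
$Z$. As $W\subset Z$, we obtain $\dim Z>\dim W$.
\end{proof}

\subsection{Kodaira fibrations with trivial monodromy}

Let $k\subset\F$ contain $\F_q$ and the $b_i$.

\begin{lemma}\label{extend}
Let $B$ be a smooth projective geometrically connected curve over $k$, and let
$c\in k(B)$ be nonconstant. Suppose that the Galois representation $H^1(Y_c)$ of
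$k(B)$ is unramified at every closed point of $B$. Then $Y_c$ is the generic fibre
of a Kodaira fibration over $B$.
\end{lemma}

\begin{proof}
The Jacobian of $Y_c$ has good reduction everywhere, by the
N\'eron--Ogg--Shafarevich criterion. A curve of genus at least $2$ has stable
reduction whenever its Jacobian has semistable reduction \cite[Theorem~2.4]{DM};
both properties can be checked after strict henselization. So $Y_c$ has a stable
model over $B$. Its moduli map is $\varphi_b\circ c$, which is nonconstant and takes
values in $M_g$ by Theorem~\ref{main}. The stable model is thus smooth and
non-isotrivial.
\end{proof}

\begin{theorem}\label{kodaira}
For each $b$, there are a finite cover $B\to\PP^1$ over $\F$ and a Kodaira fibration
$\pi\colon S\to B$ extending the pull-back of $\mathcal Y$, whose relative Jacobian is
isogenous to $E^g\times B$ for a supersingular elliptic curve $E$ over $\F$. The sheaf
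$R^1\pi_*\Z_\ell$ is constant.
\end{theorem}

\begin{proof}
Since $\varphi_b$ factors through $M_g^{\mathrm{ss}}$, the generic fibre of $\mathcal Y$ is
supersingular. Its Jacobian is therefore isogenous to $E^g$ over an algebraic closure
of $\F(c)$ \cite[Theorem~4.2]{O74}, and so over a finite extension $\F(B)$. The Galois
group of $\F(B)$ then acts trivially on $H^1(Y_c)$. Lemma~\ref{extend} gives $\pi$, and
$R^1\pi_*\Z_\ell$ is constant. The isogeny extends over $B$ by the N\'eron mapping
property.
\end{proof}

\section{Complete families of maximal curves}\label{S:maximal}

We now take $b=0$, $Q\coloneqq q^n$ and $k\coloneqq\F_{Q^2}$. A curve $C$ over $k$ is
maximal exactly when the geometric Frobenius acts on $H^1(C)$ as $-Q$. This holds
for the Hermitian curve $v^Q+v=u^{Q+1}$, and hence for every curve that it covers
over $k$. Let $\chi\colon\Gal(\F/k)\to\Z_\ell^\times$ be the character sending the
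geometric Frobenius to $-Q$.

\subsection{Construction in arbitrary characteristic}

\begin{theorem}\label{maximal}
Assume that $n$ is odd if $q$ is odd. There is a Kodaira fibration
$\pi\colon S\to B$ of genus $g=\lfloor Q/2\rfloor$ over $k$ such that $\pi_1(B)$ acts on
$R^1\pi_*\Q_\ell$ through the scalar character $\chi$. Its fibre at any closed point of
odd degree is maximal over the residue field.
\end{theorem}

\begin{proof}
If $q$ is even, $X_0$ is the curve $y^q+y=z^{Q+1}$. The Hermitian curve covers it by
$z=u$ and $y=v+v^q+\dots+v^{Q/q}$. If $q$ is odd, $X_0$ is the curve $y^Q+y=z^{q+1}$.
The Hermitian curve covers it by $z=u^{(Q+1)/(q+1)}$ and $y=v$. In both cases $Y_0$ is
maximal over $k$.

Let $\sigma$ be the representation of $\pi_1(\A^1_k)$ on the first cohomology of the
fibres of $\mathcal Y$, tensored with $\chi^{-1}$. The point $c=0$ gives a decomposition
\[
\pi_1(\A^1_k)=\pi_1(\A^1_\F)\rtimes\Gal(\F/k).
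\]
The second factor acts trivially, since $Y_0$ is maximal. The first factor has
finite image by Theorem~\ref{kodaira}. Hence $\Ker\sigma$ defines a finite \'etale,
geometrically connected cover of $\A^1_k$. Let $B$ be its smooth completion. The
Galois group of $k(B)$ acts on $H^1(Y_c)$ through $\chi$, which is unramified, so
Lemma~\ref{extend} applies. At a closed point of degree $d$, the Frobenius acts on
the cohomology of the fibre as $(-Q)^d$. For odd $d$, this means that the fibre is
maximal over $\F_{Q^{2d}}$.
\end{proof}

\subsection{An explicit surface in characteristic $2$}

\begin{theorem}\label{explicit}
Let $q$ be even, and let $B$ be the curve $s^2+s=\tau^{Q+1}$ over $k$. The curve
\[
w+x^2w^q=x^{(Q-1)/(q-1)}+(\tau^{Q^2}+\tau)^2
\]
over $k(B)$ is the generic fibre of a Kodaira fibration $S\to B$ with the properties
in Theorem~\ref{maximal}. The base and the fibres both have genus $Q/2$, and $S$ has
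the same zeta function as $B\times B$.
\end{theorem}

\begin{proof}
The displayed curve is $Y_c$ for $c=(\tau^{Q^2}+\tau)^2$. The space $H^1(X_c)$ is the
direct sum of its isotypic parts for the $q-1$ nontrivial characters of
$\Ker A=\F_q$, and $\F_q^\times$ permutes these parts simply transitively. All these
automorphisms are defined over $k$. Hence $H^1(Y_c)=H^1(X_c)^{\F_q^\times}$ is isomorphic,
as a Galois representation of $k(B)$, to any one of the parts. By \eqref{eq:eta} with
$\lambda=1$, one of them is $H^1(D)$, where $D$ is the curve
\[
\eta_1^2+\eta_1=z^{Q+1}+cz^2.
\]

Put $t\coloneqq\tau^Q$. Then $\gamma_R(t)^2=c$ and $tR(t)=(s^Q)^2+s^Q$. Lemma~\ref{translate}
gives $h\in\F_2[\tau,\xi]$ such that the substitution $z=t+\xi$, $\eta_1=\eta+h+s^Q$ turns
$D$ into the curve $\eta^2+\eta=\xi^{Q+1}$. Thus $D$ is isomorphic to the constant curve
$B\otimes_kk(B)$.

The Hermitian curve covers $B$ by $\tau=u$ and $s=v+v^2+v^4+\dots+v^{Q/2}$. So the
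Galois group of $k(B)$ acts on $H^1(Y_c)\simeq H^1(B)$ through $\chi$, and
Lemma~\ref{extend} gives $S\to B$. For a finite extension $k'/k$, every fibre over a
point of $B(k')$ has $|B(k')|$ rational points, by the trace formula. Therefore
$|S(k')|=|B(k')|^2$.
\end{proof}

\end{document}
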